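\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=magenta]{hyperref}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Alg}{\mathtt{Alg}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\wt}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]

\title{Optimal Regret for Stochastic Online Bin Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider online bin packing when the items are independent samples from an unknown distribution or, more generally, form an arbitrary list presented in random order. Ayyadevara, Dabas, Khan and Sreenivas obtained a polynomial-time $(1+\eps)$-competitive algorithm for the first model. They asked whether the $\eps$ can be removed and whether the second model can be settled too.

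We answer both questions and determine the order of the additive loss. We give a deterministic polynomial-time algorithm that knows nothing about the input, not even its length $n$, and packs every randomly ordered list into $\Opt+O(\sqrt{\Opt\log\Opt})$ bins in expectation. This matches a lower bound of Shor [Combinatorica '86]. For general distributions and unknown $n$, the best previous additive loss was $O(\sqrt n\log^{3/4}n)$, due to Rhee and Talagrand [SICOMP '93], and it applied to i.i.d.\ items. We also show that the optimal loss drops to $\Theta(\sqrt{\Opt})$ when $n$ is given in advance.
\end{abstract}

\section{Introduction}
An instance of bin packing is a list $I$ of $n$ items with sizes in $(0,1]$. We write $\Opt(I)$ for the least number of unit bins that hold them. An online algorithm must commit each item to a bin before it sees the next one. Against an adversarial order, the best asymptotic competitive ratio exceeds $1.54$ \cite{BBD21}, which motivates two stochastic models.

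In the \emph{i.i.d.\ model}, the sizes are independent samples from an unknown distribution $F$, which may depend on $n$. In the \emph{random-order model} \cite{Ken96}, an adversary fixes $I$, and the algorithm receives $I_\sigma$, the list rearranged by a uniformly random permutation $\sigma$. An upper bound in the second model gives one in the first, by conditioning on the multiset of samples. The \emph{regret} of an algorithm $\mathcal A$ is $\E[\mathcal A(I_\sigma)-\Opt(I)]$. Its \emph{asymptotic random-order ratio} is
\[
\limsup_{k\to\infty}\ \sup_{I:\,\Opt(I)=k}\ \E[\mathcal A(I_\sigma)]/k .
\]

The uniform distribution is well understood. Shor proved that an algorithm that does not know $n$ cannot have regret $o(\sqrt{n\log n})$ on it \cite{Sho86}, and he later found an algorithm with a matching bound \cite{Sho91}. For an arbitrary distribution, Rhee and Talagrand \cite{RT93a,RT93b} achieved regret $O(\sqrt n\log^{3/4}n)$. Liu and Li \cite{LL21} achieved regret $O(\sqrt n)$ in both models, provided that $n$ is known. These bounds give ratio $1$ for a fixed $F$, but they give no bound on the ratio when most items are tiny and $\Opt\ll\sqrt n$.

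Two earlier algorithms are nearly optimal relative to $\Opt$ itself. Fischer \cite{Fis19} gave a randomized, exponential-time algorithm with random-order ratio $1+\eps$. Ayyadevara, Dabas, Khan and Sreenivas \cite{ADKS22} gave a deterministic algorithm for the i.i.d.\ model that turns any offline asymptotic $\alpha$-approximation into an online algorithm with ratio $\alpha+\eps$. In particular, they obtain ratio $1+\eps$ in linear time. They left open whether ratio $1$ is attainable and whether the random-order model can be settled as well. A separate line of work studies the random-order ratio of Best-Fit \cite{Ken96,HKS24}, which is bounded away from $1$.

\subsection{Our Contributions}
\noindent\textbf{Unknown number of items.} Our main result is the following.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time online algorithm $\Alg$, which is not told $n$, such that every list $I$ satisfies
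\[
\E[\Alg(I_\sigma)]\le \Opt(I)+C\sqrt{\Opt(I)\log(1+\Opt(I))}.
\]
In particular, the asymptotic random-order ratio of $\Alg$ is exactly $1$.
\end{theorem}

Since $\sqrt{x\log(1+x)}$ is concave, Jensen's inequality gives the i.i.d.\ version.

\begin{corollary}
If $I$ consists of $n$ independent samples from any distribution on $(0,1]$, then
\[
\E[\Alg(I)]\le \E[\Opt(I)]+C\sqrt{\E[\Opt(I)]\log(1+\E[\Opt(I)])}.
\]
Thus the ratio tends to $1$ whenever $\E[\Opt(I)]\to\infty$, however the distribution depends on $n$.
\end{corollary}

By Shor's lower bound, both statements are tight up to the value of $C$ (see Section~\ref{sec:lower}). As far as we know, regret $O(\sqrt{n\log n})$ for general distributions is new even if the distribution is known and running time is ignored. Our running time is polynomial but not linear, so the algorithm of \cite{ADKS22} remains faster for a fixed $\eps$.

\medskip\noindent\textbf{Known number of items.} Here we replace $n$ by $\Opt$ in the bound of \cite{LL21} and prove a matching lower bound.

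\begin{theorem}\label{thm:known}
If $n$ is given in advance, a deterministic polynomial-time algorithm has regret $O(\sqrt{\Opt(I)})$ on every list $I$ in random order.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every large $n$ there is a distribution on three sizes for which every online algorithm has regret $\Omega(\sqrt n)$ on $n$ independent samples. This holds even for randomized algorithms that know $n$ and the distribution.
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|c|l|}
\hline
\textbf{Reference}&\textbf{Model}&\textbf{Needs $n$}&\textbf{Guarantee}\\\hline\hline
\cite{Sho91}&i.i.d.\ uniform&no&regret $O(\sqrt{n\log n})$\\
\cite{RT93b}&i.i.d.&no&regret $O(\sqrt n\log^{3/4}n)$\\
\cite{ADKS22}&i.i.d.&no&ratio $1+\eps$, linear time\\
\cite{Fis19}&random order&no&ratio $1+\eps$, exponential time\\
\cite{LL21}&random order&yes&regret $O(\sqrt n)$\\\hline
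Theorem~\ref{thm:main}&random order&no&regret $O(\sqrt{\Opt\log\Opt})$, tight\\
Theorem~\ref{thm:known}&random order&yes&regret $O(\sqrt{\Opt})$, tight\\\hline
\end{tabular}
\caption{Earlier guarantees and ours.}
\end{table}

\noindent\textbf{Techniques.} As in \cite{RT93b,LL21,ADKS22}, a packing of past items serves as a \emph{blueprint} whose slots are filled by new items. If the input can stop at any moment, the bins of the blueprint must be opened gradually. Requiring each item to use a slot that is already open leads to upright matching, where the factor $\log^{3/4}n$ cannot be avoided \cite{Sho86,LS89}. We let an item take a slot that is not yet due, by opening its bin early. This costs at most one bin, and the cost disappears once the bin falls due.

What remains is a balancing problem. The sizes are grouped into $m$ ordered buckets, and an item may be moved to the adjacent bucket of larger sizes. The \emph{average} overload of a bucket must be $O(\log m)$ when the input stops. Shor \cite{Sho91} also used a balls-into-buckets process, for the uniform distribution. Correcting imbalances scale by scale goes back to \cite{AKT84}, and online strategies that control Haar coefficients appear in \cite{DFGR19,BF22}.

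We control the coefficients in Alpert's piecewise linear wavelet basis \cite{Alp93} instead. The key step is Lemma~\ref{lem:flow}. It gives each of the $\log m$ scales a correcting flow of typical strength $1/\sqrt{\log m}$, in any prescribed directions, while the total flow stays bounded at every point. Because the directions are arbitrary, the algorithm needs no random bits and the analysis needs no independence between arrivals. Finally, geometric grouping in the style of Karmarkar and Karp \cite{KK82} makes the loss depend on $\Opt$ rather than on $n$.

\section{Notations \& Preliminaries}
The total size of a list $J$ is $\wt(J)$. We fix the instance $I$, put $W=\wt(I)$, and let $x_1,\dots,x_n$ be its items in random order. Logarithms are to base $2$, $[k]=\{1,\dots,k\}$, and $x^+=\max(x,0)$. The letter $C$ denotes absolute constants, and $X\lesssim Y$ means $X\le CY$. For a random variable, $\norm X_q=(\E|X|^q)^{1/q}$. Running times refer to rational sizes written in binary.

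We use Doob's maximal inequality and Rosenthal's inequality \cite{Ros70}. The latter states that, for $q\ge2$ and independent centered variables $X_i$,
\[
\Big\|\sum X_i\Big\|_q\le C_q\Big[\Big(\sum\E X_i^2\Big)^{1/2}+\Big(\sum\E|X_i|^q\Big)^{1/q}\Big].
\]
Recall also that Next-Fit packs a list $J$ online into at most $2\wt(J)+1$ bins.

\subsection{The Configuration LP}
A \emph{configuration} is a multiset of sizes with sum at most $1$. Let $\LP(J)$ be the minimum of $\sum_cz_c$ over nonnegative weights on configurations that cover each size at least as often as it occurs in $J$. Clearly $\LP(J)\le\Opt(J)$.

Call $f:(0,1]\to[0,1]$ \emph{admissible} if it is nondecreasing and its sum over every configuration is at most $1$. Such a function satisfies $f(x)\le1/\lfloor1/x\rfloor\le2x$. A dual solution $(\pi_s)$ extends to the admissible function $x\mapsto\max(\{0\}\cup\{\pi_s:s\le x\})$. Duality therefore gives
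\begin{equation}\label{eq:dual}
\LP(J)=\max_{f\text{ admissible}}\ \sum_{x\in J}f(x).
\end{equation}
It follows that $\wt(J)\le\LP(J)\le2\wt(J)$, that $\LP$ is subadditive, and that $\LP$ does not increase when items are removed or made smaller.

\begin{lemma}[\cite{KK82}]\label{lem:kk}
Given a list $J$, each of the following can be computed in deterministic polynomial time.
\begin{enumerate}
\item A feasible solution $z$ of value at most $\LP(J)+1$, with at most as many nonzero entries as $J$ has distinct sizes.
\item A packing of $J$ into $\LP(J)+O(\log^2(2+\LP(J)))$ bins.
\end{enumerate}
\end{lemma}

\subsection{Random Prefixes}
\begin{lemma}\label{lem:max}
Fix a set of $pn$ arrival positions and an ordered sequence of $k$ items of $I$. Let $D_r$ be the number of the first $r$ of these items that arrive at those positions, minus $pr$. Then $\E[\max_{r\le k}|D_r|]\le8\sqrt{pk}$.
\end{lemma}
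\begin{proof}
Extend the sequence to all $n$ items. We have $\E D_r^2\le pr$, and $D_r/(n-r)$ is a martingale for $r<n$. For $k\le n/2$, Doob's inequality gives the bound $2n\sqrt{pk}/(n-k)\le4\sqrt{pk}$. For $k>n/2$, note that $D_n=0$, and apply this bound to $\lfloor n/2\rfloor$ items at each end of the sequence.
\end{proof}

In the next two lemmas, $S=(x_1,\dots,x_M)$ with $M\ge1$, and $p=M/n$. The list $T$ consists of the next $t$ items, where $t\le2M$.

\begin{lemma}\label{lem:prefix}
$\E[\LP(S)]\le p\,\LP(I)+C\sqrt{pW}$.
\end{lemma}
\begin{proof}
Order $I$ by nonincreasing size, so that its $r$th item has size at most $W/r$. Define $D_r$ for this order and the first $M$ positions. Let $f$ attain the maximum in \eqref{eq:dual} for $S$. Let $f_r\le\min(1,2W/r)$ be its value on the $r$th item, and put $f_{n+1}=0$. Summation by parts gives
\[
\LP(S)-p\,\LP(I)\le\sum_{r=1}^n(f_r-f_{r+1})D_r\le\sum_{i\ge0}\min(1,2^{1-i}W)\max_{r\le\min(n,2^{i+1})}|D_r|.
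\]
By Lemma~\ref{lem:max}, the expectation is at most $C\sqrt p\sum_i2^{i/2}\min(1,2^{1-i}W)\lesssim\sqrt{pW}$.
\end{proof}

\begin{lemma}\label{lem:weight}
Let $\wt_\delta(J)$ be the total size of the items of $J$ that have size at most $\delta$. Then
\[
\E\Big[\big(\wt_\delta(T)-\tfrac tM\wt_\delta(S)\big)^2\Big]\le6\delta pW.
\]
\end{lemma}
\begin{proof}
The difference equals $\sum_j\alpha_jX_j$, where $X_j=x_j\mathbf 1[x_j\le\delta]$, $\sum\alpha_j=0$ and $\sum\alpha_j^2=t+t^2/M\le6M$. By exchangeability, its second moment is $(\E X_1^2-\E X_1X_2)\sum\alpha_j^2\le(\delta W/n)\cdot6M$.
\end{proof}

\section{Online Bin Packing under the Random-Order Model}
Section~\ref{sec:balance} solves the balancing problem, and Section~\ref{sec:blueprint} uses the solution to pack one stage of the input. Sections~\ref{sec:known} and~\ref{sec:unknown} prove Theorems~\ref{thm:known} and~\ref{thm:main}, respectively.

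In Sections~\ref{sec:balance} and~\ref{sec:blueprint}, $N$ is a power of two with $2\le N\le n$. The \emph{sample} $S$ consists of the first $N-1$ items. The \emph{stage} $T$ consists of the next $t=\min(N,n-N+1)$ items. The algorithm does not know $t$.

\subsection{Bucket Balancing}\label{sec:balance}
Let $y_1\ge\dots\ge y_{N-1}$ be the sizes in $S$, and put $y_0=1$. For a size $x$, let $a(x)$ count the items of $S$ larger than $x$, and let $a'(x)$ count those of size at least $x$. The \emph{rank interval} of $x$ is $(a(x),a'(x)+1]\subseteq(0,N]$. Observe that
\begin{equation}\label{eq:fits}
x\le y_r\qquad\text{for all integers }0\le r\le a'(x).
\end{equation}
We represent the $\tau$th item of the stage by the uniform probability measure $\mu_\tau$ on its rank interval.

A \emph{band} is a subinterval of $(0,N]$ with integer endpoints, divided from left to right into $m=2^d\ge2$ half-open \emph{buckets} $B_1,\dots,B_m$ of the same integer width $b$. The \emph{quota} of $B_i$ is $b_i=b$ for $i>1$, and $b_1=2b$.

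\begin{lemma}[Balancing Lemma]\label{lem:balance}
Fix a band. There is a deterministic polynomial-time online procedure that, in each step $\tau$, gives the mass $\mu_\tau(B_1)$ to $B_1$ and divides the mass $\mu_\tau(B_i)$ between $B_i$ and $B_{i-1}$ for each $i>1$, with the following guarantee. If $\Lambda_i$ is the total mass given to $B_i$ in $t$ steps and $\theta=t/N+1/m$, then
\[
\Big\|\sum_{i=1}^m(\Lambda_i-\theta b_i)^+\Big\|_2\lesssim m+\frac{m^2d^2}{b}.
\]
\end{lemma}

To describe the procedure, rescale the band so that $B_i=(i-1,i]$. The \emph{dyadic intervals} are obtained by repeatedly halving $(0,m]$, down to the buckets. For a dyadic interval $H$ of length $|H|\ge2$, let $\zeta\in(-1,1]$ be the increasing affine coordinate on $H$. The two \emph{wavelets} of $H$ vanish outside $H$, and on $H$ they equal
\[
\psi_H^1=2|\zeta|-1,\qquad\psi_H^2=3\zeta-2\operatorname{sgn}\zeta .
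\]
They are orthogonal to each other and to all affine functions on $H$. They satisfy $|\psi_H^1|\le1$, $|\psi_H^2|\le2$, $\int(\psi_H^1)^2=|H|/3$ and $\int(\psi_H^2)^2=|H|$. Together with the functions $1$ and $2x/m-1$, the wavelets form an orthogonal family of $2m$ functions. This family is therefore a basis of the space of functions that are affine on each bucket. Put
\[
\eta=\frac1{36\lceil\sqrt d\,\rceil}.
\]

\begin{lemma}[Bounded flows]\label{lem:flow}
Given any sign $\eps_\psi\in\{-1,1\}$ for each wavelet $\psi$, one can compute numbers $g_H\in(0,1]$ such that the continuous function $u$ defined by
\begin{equation}\label{eq:u}
u(0)=0,\qquad u'=\eta\sum_{|H|\ge2}\frac{g_H}{|H|}\big(\eps_{\psi_H^1}\psi_H^1+\eps_{\psi_H^2}\psi_H^2\big)
\end{equation}
satisfies $u(m)=0$ and $|u|\le1$. Moreover, for each length $\ell\ge2$, the average of $g_H^{-16}$ over the dyadic intervals of length $\ell$ is at most $C$.
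\end{lemma}
\begin{proof}
Each wavelet of $H$ is orthogonal to $1$ and $x$. Hence its primitive vanishes outside $H$ and has mean zero on $H$. So $u(m)=0$, and the mean $M_H$ of $u$ on $H$ depends only on the terms of \eqref{eq:u} that belong to strict ancestors of $H$. We may thus define, from the root downwards,
\[
g_H=1-|M_H|.
\]
At the root, $M_H=0$. Let $u_H$ be the part of $u$ contributed by $H$ and its ancestors. Its mean on $H$ is $M_H$, and its means on the halves $H_-,H_+$ of $H$ are $M_{H_-},M_{H_+}$.

Put $\kappa=12\eta\le1/3$. We show by induction from the root that
\begin{equation}\label{eq:osc}
|u_H-M_H|\le\kappa g_H\quad\text{on }H .
\end{equation}
Note that \eqref{eq:osc} implies $g_{H_\pm}\ge\frac23g_H>0$. So if it holds for all strict ancestors of $H$, then the ancestor $H'$ that lies $i$ levels above $H$ has $0<g_{H'}\le(3/2)^ig_H$. Consequently, on $H$,
\[
|u_H'|\le3\eta\,\frac{g_H}{|H|}\sum_{i\ge0}\Big(\frac34\Big)^i=\frac{\kappa g_H}{|H|},
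\]
which proves \eqref{eq:osc}. If $|H|=2$, then $u=u_H$ on $H$, and so $|u|\le|M_H|+\kappa g_H\le1$ there.

Next, $M_{H_+}+M_{H_-}=2M_H$ and $g_H\le1+M_H$. Hence \eqref{eq:osc} gives $1+M_{H_\pm}=(1+M_H)(1\pm h)$ for some $h$ with $|h|\le\kappa$. For $|h|\le1/3$ we have
\[
\tfrac12\big((1+h)^{-16}+(1-h)^{-16}\big)\le1+Ch^2 .
\]
Since $\kappa^2\le1/d$, the average of $(1+M_H)^{-16}$ on any level is at most $(1+C/d)^d\le e^C$. The same argument applies to $(1-M_H)^{-16}$, and $g_H^{-16}$ is at most the sum of these two quantities.
\end{proof}

\noindent\textbf{The balancing procedure.} Let $\beta=b/N$. On the rescaled band, define the signed measure $\nu_\tau=\mu_\tau-\beta\,dx$. We write $\nu(\varphi)$ for the integral of a function $\varphi$ against a measure $\nu$. The procedure keeps a signed measure $L_\tau$, of which it stores only the integrals of the wavelets. It also keeps a \emph{backlog} $Q_\tau(i)$ for each $i\in[m-1]$. All of these start at zero. Step $\tau$ is as follows.
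\begin{enumerate}
\item Set $\eps_\psi=-1$ if $L_{\tau-1}(\psi)>0$, and $\eps_\psi=1$ otherwise. Let $u_\tau$ be the function that Lemma~\ref{lem:flow} gives for these signs.
\item Set $L_\tau=L_{\tau-1}+\nu_\tau+\frac\beta4u_\tau'(x)\,dx$.
\item For each $i\in[m-1]$, request the flow $f_\tau(i)=\frac\beta4(1+u_\tau(i))\in[0,\beta/2]$ from $B_{i+1}$ to $B_i$. Out of the mass $\mu_\tau(B_{i+1})$, give $\min\{\mu_\tau(B_{i+1}),\,Q_{\tau-1}(i)+f_\tau(i)\}$ to $B_i$ and the rest to $B_{i+1}$. Set
\[
Q_\tau(i)=\big(Q_{\tau-1}(i)+f_\tau(i)-\mu_\tau(B_{i+1})\big)^+.
\]
\end{enumerate}
The numbers $g_H$ are computed afresh from the signs in every step, by a recursion of depth $d$. The stored numbers are sums and differences of polynomially many rationals of polynomial length. Thus the procedure runs in polynomial time.

\subsubsection{Concentration Bounds for the Balancing Procedure}
For a sequence $\xi_1,\dots,\xi_t$ and $0\le s\le t$, let $\xi[s]=\xi_{t-s+1}+\dots+\xi_t$ denote the sum of its last $s$ terms. The first lemma is stated in the original coordinates on $(0,N]$.

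\begin{lemma}\label{lem:noise}
Let $\varphi:(0,N]\to[-2,2]$ be a fixed measurable function that vanishes outside an interval of length $\lambda\ge1$ with integer endpoints. Put $\xi_\tau=\mu_\tau(\varphi)-\frac1N\int\varphi$. Then for every $k\ge1$,
\[
\Big\|\max_{s\le\min(k,t)}|\xi[s]|\Big\|_{24}\lesssim\sqrt{1+k\lambda/N}.
\]
\end{lemma}
\begin{proof}
We may assume that $k\le t\le N$. Fix a total order on the items of $I$ in which sizes are nonincreasing. Let $\rho_\tau$ be the number of sample items that precede the $\tau$th stage item in this order. Given the sequence of sizes, items of equal size are arranged uniformly at random. So if the $\tau$th stage item has size $x$, then $\rho_\tau$ is conditionally uniform on $\{a(x),\dots,a'(x)\}$. Writing $\varphi_r=\int_r^{r+1}\varphi$, we get
\[
\mu_\tau(\varphi)=\E[\varphi_{\rho_\tau}\mid\text{sizes}].
\]
By Jensen's inequality, it suffices to prove the bound with $\varphi_{\rho_\tau}$ in place of $\mu_\tau(\varphi)$.

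The relative order of the first $N-1+t$ items is a uniformly random permutation. We may therefore realize it by independent uniform points of $[0,1]$. Let $P=(P_0,\dots,P_{N-1})$ be the lengths of the gaps that the first $N-1$ points cut out of $[0,1]$. Given $P$, the $\rho_\tau$ are independent and equal $r$ with probability $P_r$. Let $\bar\varphi=\sum_r\varphi_rP_r$, and let $P_*$ be the sum of the $\lambda$ numbers $P_r$ that correspond to the given interval.

Conditionally on $P$, the inequalities of Doob and Rosenthal bound the $L^{24}$ norm of
\[
\max_{s\le k}\Big|\sum_{\tau=t-s+1}^t(\varphi_{\rho_\tau}-\bar\varphi)\Big|
\]
by $C\sqrt{1+kP_*}$. Since $\E P_r^{12}\le12!/N^{12}$, we have $\norm{P_*}_{12}\lesssim\lambda/N$. So the unconditional norm is at most $C\sqrt{1+k\lambda/N}$.

It remains to bound $k|\bar\varphi-\frac1N\int\varphi|$. Write $P_r=E_r/\Gamma$, where the $E_r$ are independent exponential variables of mean $1$ and $\Gamma$ is their sum. Then $\Gamma$ is independent of $P$, so $\E[E_r\mid P]=NP_r$. Hence
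\[
N\bar\varphi-\int\varphi=\E\Big[\sum_r\varphi_r(E_r-1)\,\Big|\,P\Big].
\]
By Rosenthal's inequality, this has $L^{24}$ norm at most $C\sqrt\lambda$. Finally, $k\sqrt\lambda/N\le\sqrt{k\lambda/N}$.
\end{proof}

The second lemma allows arbitrary dependence between the noise and the drift that opposes it.

\begin{lemma}\label{lem:drift}
Let $\xi_\tau$ be real and $\gamma_\tau$ positive random variables, for $\tau\in[t]$. Let $A>0$, and let $s_0$ be a positive integer. Put $\Xi_i=\max_{s\le\min(2^is_0,t)}|\xi[s]|$. Suppose that $\norm{\Xi_i}_{24}\lesssim2^{i/2}A$ for all $i\ge0$, and that $\norm{1/\gamma_\tau}_{16}\lesssim s_0/A$ for all $\tau$. Then
\[
\Big\|\max_{0\le s\le t}\big(|\xi[s]|-\gamma[s]\big)\Big\|_4\lesssim A .
\]
\end{lemma}
\begin{proof}
Consider the indices $i\ge1$ with $k_i:=2^{i-1}s_0<t$, and put $G_i=\gamma[k_i]$. The inequality between the arithmetic and harmonic means gives $1/G_i\le k_i^{-2}\sum_{\tau>t-k_i}1/\gamma_\tau$. So $\norm{1/G_i}_{16}\lesssim2^{-i}/A$. The maximum in the statement is nonnegative and is at most
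\[
\Xi_0+\sum_i(\Xi_i-G_i)^+\le\Xi_0+\sum_i\Xi_i^3/G_i^2 .
\]
By H\"older's inequality, $\norm{\Xi_i^3/G_i^2}_4\le\norm{\Xi_i}_{24}^3\norm{1/G_i}_{16}^2\lesssim2^{-i/2}A$. These bounds sum to $O(A)$.
\end{proof}

\subsubsection{Analysis of the Balancing Procedure}
We return to the rescaled coordinates and bound $L_t$ and the backlogs separately.

\begin{claim}\label{cl:L}
$\big\|\sum_{i=1}^mL_t(B_i)^2\big\|_2\lesssim b+md^2$.
\end{claim}
\begin{proof}
Let $\psi$ be a wavelet of an interval $H$ of length $\ell$. Put $\Delta_\tau=L_\tau(\psi)$ and $\xi_\tau=\nu_\tau(\psi)$. By orthogonality,
\[
\Delta_\tau=\Delta_{\tau-1}+\xi_\tau+\eps_\psi\gamma_\tau,\qquad\gamma_\tau=\frac{\beta\eta g_H}{4\ell}\int\psi^2\in\Big[\frac{\beta\eta g_H}{12},\,1\Big],
\]
where $\eps_\psi$ and $g_H$ take their values from step $\tau$.

Suppose that $\Delta_t>0$, and let $t-s$ be the last time at which $\Delta\le0$. Then $\eps_\psi=-1$ in the last $s-1$ steps, so $\Delta_t\le2+\xi[s]-\gamma[s]$. If $\Delta_t\le0$, we argue in the same way from the last time at which $\Delta>0$, or from time $0$ if there is none. In both cases,
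\begin{equation}\label{eq:path}
|\Delta_t|\le2+\max_{0\le s\le t}\big(|\xi[s]|-\gamma[s]\big).
\end{equation}

Now choose $\psi$ uniformly among the wavelets of the intervals of length $\ell$, independently of the input. We apply Lemma~\ref{lem:drift} on the product space, with
\[
A=\ell/\eta,\qquad s_0=\lceil\ell/(\beta\eta^2)\rceil .
\]
Lemma~\ref{lem:noise} with $\lambda=\ell b$ gives $\norm{\Xi_i}_{24}\lesssim\sqrt{1+2^is_0\ell\beta}\lesssim2^{i/2}A$. Lemma~\ref{lem:flow} holds for every choice of signs, so it gives $\norm{1/\gamma_\tau}_{16}\lesssim1/(\beta\eta)\le s_0/A$. Therefore \eqref{eq:path} yields $\norm{\Delta_t}_4\lesssim\ell/\eta$. There are $2m/\ell$ wavelets on this level, and so, by Jensen's inequality,
\[
\bigg\|\sum_{\psi\text{ on this level}}\frac{L_t(\psi)^2}{\int\psi^2}\bigg\|_2\lesssim\frac m\ell\cdot\frac1\ell\cdot\frac{\ell^2}{\eta^2}\lesssim md .
\]

The two remaining basis functions $\varphi$ are orthogonal to every $u_\tau'$. For them, Lemma~\ref{lem:noise} with $\lambda=mb$ gives $\norm{L_t(\varphi)^2}_2\lesssim mb$, while $\int\varphi^2\ge m/3$. The indicators of the buckets are orthonormal and lie in the span of the basis. Bessel's inequality thus bounds $\sum_iL_t(B_i)^2$ by the sum of $L_t(\varphi)^2/\int\varphi^2$ over all basis functions $\varphi$. Adding up the $d$ levels proves the claim.
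\end{proof}

\begin{claim}\label{cl:Q}
$\norm{Q_t(i)}_4\lesssim1$ for every $i\in[m-1]$.
\end{claim}
\begin{proof}
Put $\xi_\tau=\nu_\tau(B_{i+1})=\mu_\tau(B_{i+1})-\beta$. Unrolling the recursion for $Q$ and using $f_\tau(i)\le\beta/2$ gives $Q_t(i)\le\max_{0\le s\le t}(|\xi[s]|-\beta s/2)$. Apply Lemma~\ref{lem:drift} with $A=1$, $s_0=\lceil1/\beta\rceil$ and $\gamma_\tau=\beta/2$. Its hypothesis on $\Xi_i$ follows from Lemma~\ref{lem:noise} with $\lambda=b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Set $f_\tau(0)=f_\tau(m)=Q_t(0)=Q_t(m)=0$. The total mass moved from $B_{i+1}$ to $B_i$ is $\sum_\tau f_\tau(i)-Q_t(i)$. Since $u_\tau(0)=u_\tau(m)=0$, we have
\[
f_\tau(i)-f_\tau(i-1)\le\frac\beta4\int_{B_i}u_\tau'+\frac\beta4\mathbf 1[i=1].
\]
Consequently,
\[
\Lambda_i\le\beta t+L_t(B_i)+Q_t(i-1)+\frac{\beta t}4\mathbf 1[i=1].
\]
On the other hand, $\theta b_i\ge\beta t+b/m+\beta t\,\mathbf 1[i=1]$. Using $(x-y)^+\le x^2/(4y)$ for $y>0$, we obtain
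\[
(\Lambda_i-\theta b_i)^+\le\frac m{4b}L_t(B_i)^2+Q_t(i-1).
\]
Sum over $i$ and apply Claims~\ref{cl:L} and~\ref{cl:Q}.
\end{proof}

\subsection{Blueprint Packing with Due Times}\label{sec:blueprint}
Put $w=\wt(S)$ and $p=(N-1)/n$. We call a stage \emph{heavy} if $w\ge16$, and \emph{light} otherwise.

\begin{lemma}[Stage Lemma]\label{lem:stage}
There is a deterministic polynomial-time procedure that, given $S$ with $w\ge16$, packs $T$ online into new bins without knowing $t$. If $X$ is the number of bins it uses, with $X=0$ when the stage is light, then
\[
\E[X]\le\frac tn\,\LP(I)+Cp^{1/4}\sqrt{W\log(2+W)}.
\]
\end{lemma}

\noindent\textbf{Parameters.} Let $R$ be the largest power of two with $R\le w$, so that $16\le R\le N-1$ and $w<2R$. Let $m=2^d$ be the largest power of two with $m^2\log R\le R$. Then $m\ge2$ and
\begin{equation}\label{eq:param}
md\le R/m\le2\sqrt{R\log R}.
\end{equation}
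Put $K=\min(N,2Rm^2)$. We use the bands $(0,R],(R,2R],\dots,(K/2,K]$, of which there are at most $2d+2$. Each band is divided into $m$ buckets.

An item is \emph{small} if its size is at most $\delta=1/m^2$, and \emph{large} otherwise. A large item $x$ has $a'(x)<wm^2<2Rm^2$, so its rank interval lies in $(0,K]$.

\medskip\noindent\textbf{The blueprint.} Form a list $\mathcal B$ of \emph{slots} as follows.
\begin{itemize}
\item For each bucket whose left endpoint $r$ satisfies $y_r>\delta$, include as many slots of size $y_r$ as the quota of the bucket.
\item Include $h=1+\lfloor\wt_\delta(S)\,m^2/(m-1)\rfloor$ slots of size $1/m$, for the small items.
\end{itemize}
Compute a solution $z$ for $\mathcal B$ by Lemma~\ref{lem:kk}(1). For every configuration $c$ with $z_c>0$, imagine an infinite sequence of bins, each divided into slots according to $c$. Give these bins the \emph{due times} $0,\,1/z_c,\,2/z_c,\dots$. A \emph{request} for size $s$ is served by an unused slot of size exactly $s$ with the earliest due time. A bin is opened only when one of its slots is used.

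\medskip\noindent\textbf{Packing the stage.} Feed every item of the stage, large or small, to the balancing procedure of every band. Then pack the item as follows.
\begin{itemize}
\item Small items are packed by Next-Fit into \emph{containers} of capacity $1/m$. Each new container is placed by a request for size $1/m$.
\item The \emph{class} of a large item is the set of buckets that meet its rank interval. For each class and each bucket, we record the mass that items of the class have given to the bucket, and the number of items of the class that were assigned to it. After the unit mass of the current item has been distributed, some bucket has, for this class, a number strictly smaller than its mass. Assign the item to the first such bucket. If its left endpoint is $r$, place the item by a request for size $y_r$.
\end{itemize}
The bucket chosen for a large item $x$ belongs to the class of $x$ or immediately precedes a member of that class. Thus $r\le a'(x)$, and \eqref{eq:fits} gives $\delta<x\le y_r$. So the requested size occurs in $\mathcal B$, and the item fits in its slot. All of these steps take polynomial time.

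\begin{claim}\label{cl:round}
The number of large items assigned to a bucket exceeds the total mass given to that bucket by at most $6$.
\end{claim}
\begin{proof}
For each class, the number exceeds the mass by less than $1$, and it is zero if the mass is zero. If $x>x'$, then $a'(x)\le a(x')$. So the last bucket in the class of $x$ comes no later than the first bucket in the class of $x'$. Hence a bucket lies in at most three distinct classes: its own singleton, one that contains its left neighbor, and one that contains its right neighbor. A bucket receives mass only from classes that contain it or its right neighbor, and there are at most six of those.
\end{proof}

\begin{claim}\label{cl:lp}
$\LP(\mathcal B)\le\LP(S)+CR/m$.
\end{claim}
\begin{proof}
Let $\mathcal B_2$ consist of the slots of the first buckets of the bands, and let $\mathcal B_1$ consist of the slots of all other buckets. If a bucket $(r,r+b]$ contributes to $\mathcal B_1$, match its slots to the sample items $y_{r-b+1},\dots,y_r$. This maps $\mathcal B_1$ injectively to large items of $S$ of no smaller size. Therefore $\LP(\mathcal B_1)\le\LP(S)$ and $\wt(\mathcal B_1)\le w-\wt_\delta(S)$.

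A band starting at $r\ge R$ contributes at most $2ry_r/m\le\frac4m\sum_{r/2<j\le r}y_j$ to $\wt(\mathcal B_2)$. Hence $\wt(\mathcal B_2)\le2R/m+4w/m\le10R/m$. Also $h/m\le(1+2/m)\wt_\delta(S)+1/m$. It follows that
\[
\LP(\mathcal B_1\cup\mathcal B_2)\le\LP(S)+20R/m,\qquad\wt(\mathcal B)\le w+15R/m .
\]

Take an optimal solution for $\mathcal B_1\cup\mathcal B_2$ and delete surplus slots, splitting configurations as needed, so that it covers this list exactly. Add to each configuration as many slots of size $1/m$ as fit. If this supplies at least $h$ such slots, we are done. Otherwise, supply exactly the missing amount with the configuration made of $m$ such slots. Every configuration in use is then at least $(1-1/m)$ full. So the value of the solution is at most
\[
(1+2/m)\wt(\mathcal B)\le w+CR/m\le\LP(S)+CR/m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Let $\theta=t/N+1/m\le3/2$. For a given $R$, define
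\[
Y_R=\sum_{\text{bands}}\ \sum_{i=1}^m(\Lambda_i-\theta b_i)^+,\qquad Z_R=2m\Big|\wt_\delta(T)-\frac t{N-1}\wt_\delta(S)\Big| .
\]
We first bound $X$ for a fixed input on which the stage is heavy.

The number of bins with due time less than $\theta$ is
\[
\sum_c\lceil\theta z_c\rceil\le\theta(\LP(\mathcal B)+1)+(2d+2)m+1\le\frac tN\LP(S)+C\sqrt{R\log R}.
\]
Here we used Claim~\ref{cl:lp}, the bound $\LP(S)\le4R$, and \eqref{eq:param}. For every size, these bins contain at least $\theta$ times as many slots as $\mathcal B$ does. A later slot of a given size is used only after all these slots of that size are taken, and each such use opens at most one further bin.

By Claim~\ref{cl:round}, the requests from the buckets exceed their shares $\theta b_i$ by at most $Y_R+6(2d+2)m$ in total. Every container but the last holds more than $(m-1)/m^2$, so there are at most $1+\wt_\delta(T)\,m^2/(m-1)$ containers. Since $m\le N-1$, we have $\theta\ge t/(N-1)$. So the number of containers exceeds its share $\theta h$ by at most $1+Z_R$. Altogether,
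\begin{equation}\label{eq:stage}
X\le\frac tN\LP(S)+C\sqrt{R\log R}+Y_R+Z_R .
\end{equation}

The parameter $R=R(S)$ is random, and conditioning on it would bias the rest of the input. We avoid conditioning as follows. The variables $Y_R$ and $Z_R$ make sense for every \emph{fixed} power of two $R$ with $16\le R\le\min(W,N-1)$, whatever the sample is. All sums over $R$ below are over these values.

For fixed $R$, the bucket widths of the successive bands are $R/m,R/m,2R/m,4R/m,\dots$. Lemma~\ref{lem:balance} and \eqref{eq:param} give
\[
\norm{Y_R}_2\lesssim md+m^3d^2/R\lesssim\sqrt{R\log R}.
\]
Lemma~\ref{lem:weight} gives $\E Z_R^2\le24pW$.

Let $\pi_R$ be the probability that the stage is heavy and $R(S)=R$. Markov's inequality gives $R\pi_R\le\min(R,\E w)\le\sqrt{R\cdot pW}$. By the Cauchy--Schwarz inequality, the two middle terms of \eqref{eq:stage} contribute to $\E[X]$ at most
\[
C\sum_R\sqrt{\pi_R}\sqrt{R\log R}\lesssim\sqrt{\log(2+W)}\sum_R(R\cdot pW)^{1/4}\lesssim p^{1/4}\sqrt{W\log(2+W)}.
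\]
The last term contributes at most $(\sum_R\E Z_R^2)^{1/2}\lesssim\sqrt{pW\log(2+W)}$. By Lemma~\ref{lem:prefix}, the first term contributes at most $\frac tn\LP(I)+C\sqrt{pW}$.
\end{proof}

Both algorithms below send the first item, and all items of light stages, to a single run of Next-Fit. For any sample $S$ of $M=pn$ items followed by a stage $T$ of $t\le2M$ items, Lemma~\ref{lem:weight} with $\delta=1$ gives
\begin{equation}\label{eq:light}
\E\big[\wt(T)\,\mathbf 1[\wt(S)<16]\big]\le2\min(pW,16)+\sqrt{6pW}\lesssim\sqrt{pW}.
\end{equation}

\subsection{The Algorithm for Known \texorpdfstring{$n$}{n}}\label{sec:known}
When $n$ is known, every stage can be made to run to completion, and no balancing is needed. The algorithm is that of Liu and Li \cite{LL21} with two changes: items are matched only within dyadic size ranges, and the leftover items go to Next-Fit.

Put $n_0=n$ and $n_i=\lceil n_{i-1}/2\rceil$, stopping when $n_i=1$. For $i\ge1$, stage $i$ has the first $n_i$ items as its sample $S$. Its items $T$ are the next $n_{i-1}-n_i\le n_i$ items. The stages are processed in decreasing order of $i$.

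In a heavy stage, pack $S$ by Lemma~\ref{lem:kk}(2) and regard each item of that packing as an empty slot. An item in the range $(2^{-k-1},2^{-k}]$ takes the smallest unused slot of the same range into which it fits. If there is none, the item \emph{overflows} and is passed to Next-Fit.

\begin{proof}[Proof of Theorem~\ref{thm:known}]
Consider stage $i$, and put $p=p_i=n_i/n$. If the stage is heavy, its blueprint has at most $\LP(S)+C\sqrt{\wt(S)}$ bins. By Lemma~\ref{lem:prefix}, the expected number of blueprint bins is at most $p\,\LP(I)+C\sqrt{pW}$.

Fix a range $(2^{-k-1},2^{-k}]$. It contains at most $2^{k+1}W$ items of $I$. Let $s$ be the size of its largest slot that is still unused at the end of the stage, or $s=2^{-k-1}$ if there is none. Items of size at most $s$ in this range never overflow and never take a slot larger than $s$. All slots larger than $s$ are taken. So the number of overflows in the range equals the number of its items larger than $s$ in $T$, minus the corresponding number in $S$.

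Apply Lemma~\ref{lem:max} to the positions of $S$ and to those of $T$, with the items of the range in nonincreasing order. Since $|T|\le|S|$, the expected number of overflows is at most $16\sqrt{2^{k+1}pW}$. Multiplying by $2^{-k}$ and summing over $k\ge0$, the overflowing items have expected total size at most $C\sqrt{pW}$. Light stages are covered by \eqref{eq:light}.

Finally, $n_i\le\frac23n_{i-1}$ gives $\sum_i\sqrt{p_i}\lesssim1$, and $n_i\le n/2^i+1$ gives $\sum_ip_i\le1+\lceil\log n\rceil/n$. As $\LP(I)\le n$, the expected number of bins is at most $\LP(I)+C\sqrt{\LP(I)}+C$.
\end{proof}

\subsection{The Algorithm for Unknown \texorpdfstring{$n$}{n}}\label{sec:unknown}
The algorithm $\Alg$ packs $x_1$ by Next-Fit. For $N=2,4,8,\dots$, it treats the items $x_N,\dots,x_{2N-1}$ as a stage whose sample consists of all earlier items. It packs a light stage by Next-Fit and a heavy stage by Lemma~\ref{lem:stage}. It stops when the input ends.

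\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_N$ be the number of items in stage $N$, and put $p_N=(N-1)/n$. The sums below run over the powers of two $N$ with $2\le N\le n$. We have $\sum_Nt_N=n-1$ and $\sum_Np_N^{1/4}\lesssim1$. Lemma~\ref{lem:stage} and \eqref{eq:light} give
\begin{align*}
\E[\Alg(I_\sigma)]&\le3+\sum_N\Big(\frac{t_N}n\LP(I)+Cp_N^{1/4}\sqrt{W\log(2+W)}\Big)\\
&\le\LP(I)+C\sqrt{W\log(2+W)}+3 .
\end{align*}
The theorem follows because $W\le\LP(I)\le\Opt(I)$, and $\Opt(I)\ge1$ for a nonempty list.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
A lower bound on the regret for i.i.d.\ items also holds in the random-order model, by averaging over the multiset of samples. Since $\Opt(I)\le n$, it suffices to state the bounds in terms of $n$.

\subsection{Unknown Number of Items}
Shor \cite{Sho86} proved the following. Suppose that the sizes are independent and uniform on $(0,1]$, and that the number of items is uniform on $[k]$ and hidden from the algorithm. Then every online algorithm has expected \emph{waste} $\Omega(\sqrt{k\log k})$, where waste is the number of bins minus the total size. The input distribution is fixed, so the bound extends to randomized algorithms.

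An optimal packing of $n$ uniform items has expected waste $O(\sqrt n)$ \cite{Lue82}. Hence every algorithm that is not told $n$ has regret $\Omega(\sqrt{n\log n})$ for infinitely many $n$. This shows that Theorem~\ref{thm:main} is tight.

\subsection{Known Number of Items}
The construction uses a rare item whose best placement depends on fluctuations that have yet to occur. Arlotto and Gurvich \cite{AG19} use a rare type in a similar way for the multi-secretary problem.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
An item has size $1/3$ with probability $n^{-1/2}$. Otherwise it has size $3/5$ or $2/5$, with equal probability. Let $a,b,r$ be the numbers of items of sizes $3/5,2/5,1/3$, and let $a_1,b_1,r_1$ be these numbers among the first $\lfloor n/2\rfloor$ items. For large $n$, Chebyshev's inequality shows that with probability at least $1/3$,
\[
|a_1-b_1|\le\sqrt n\qquad\text{and}\qquad0.45\sqrt n\le r_1\le0.55\sqrt n .
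\]
Condition on such a first half and on the algorithm's choices during it. Let $e$ be the number of bins that now hold at least two items of size $1/3$. By the central limit theorem, each of the events
\[
\mathcal E_1=\{a\ge b+r\},\qquad\mathcal E_2=\{b\ge a\text{ and }r\le1.1\sqrt n\}
\]
has conditional probability at least an absolute positive constant. An algorithm never uses fewer than $\Opt$ bins, so it suffices to show that it loses $\Omega(\sqrt n)$ bins on one of these events.

\emph{Case 1: $e\ge\sqrt n/48$.} On $\mathcal E_1$, every smaller item can be paired with an item of size $3/5$, so $\Opt=a$. None of the $e$ bins has room for an item of size $3/5$. The algorithm therefore uses at least $\Opt+e$ bins.

\emph{Case 2: $e<\sqrt n/48$.} Give value $1/2$ to the sizes $3/5$ and $2/5$, and value $1/3$ to the size $1/3$. Let $V=(a+b)/2+r/3$ be the total value. On $\mathcal E_2$ we have
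\[
\Opt\le a+\lceil(b-a)/2\rceil+\lceil r/3\rceil\le V+2 .
\]
Every bin has value at most $1$, and a bin with exactly one or two items of size $1/3$ has value at most $5/6$. After the first half, at least $r_1-2e$ bins contain an item of size $1/3$. At most $r/3$ of them can end with three such items. So the algorithm uses at least
\[
V+\frac16\Big(r_1-2e-\frac r3\Big)\ge\Opt+\frac{\sqrt n}{144}-2
\]
bins.
\end{proof}

\section{Conclusion}
In both the i.i.d.\ and the random-order model, the optimal worst-case regret of online bin packing is $\Theta(\sqrt{\Opt\log\Opt})$ when the number of items is unknown, and $\Theta(\sqrt{\Opt})$ when it is known. Deterministic polynomial-time algorithms attain both rates. We have not optimized the constants, and we do not know whether the same rates can be reached in near-linear time. Our results do not address the random-order ratio of Best-Fit, which Kenyon \cite{Ken96} conjectured to be close to $1.15$.

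\begin{thebibliography}{DFGR19}
\bibitem[ADKS22]{ADKS22} N.~Ayyadevara, R.~Dabas, A.~Khan, and K.~V.~N.~Sreenivas. Near-optimal algorithms for stochastic online bin packing. In \emph{ICALP}, 2022. Full version: arXiv:2205.03622.
\bibitem[AG19]{AG19} A.~Arlotto and I.~Gurvich. Uniformly bounded regret in the multisecretary problem. \emph{Stochastic Systems}, 9(3):231--260, 2019.
\bibitem[AKT84]{AKT84} M.~Ajtai, J.~Koml\'os, and G.~Tusn\'ady. On optimal matchings. \emph{Combinatorica}, 4:259--264, 1984.
\bibitem[Alp93]{Alp93} B.~K.~Alpert. A class of bases in $L^2$ for the sparse representation of integral operators. \emph{SIAM Journal on Mathematical Analysis}, 24(1):246--262, 1993.
\bibitem[BBD$^+$21]{BBD21} J.~Balogh, J.~B\'ek\'esi, G.~D\'osa, L.~Epstein, and A.~Levin. A new lower bound for classic online bin packing. \emph{Algorithmica}, 83(7):2047--2062, 2021.
\bibitem[BF22]{BF22} N.~Bansal and O.~N.~Feldheim. The power of two choices in graphical allocation. In \emph{STOC}, 2022. arXiv:2106.06051.
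\bibitem[DFGR19]{DFGR19} R.~Dwivedi, O.~N.~Feldheim, O.~Gurel-Gurevich, and A.~Ramdas. The power of online thinning in reducing discrepancy. \emph{Probability Theory and Related Fields}, 174:103--131, 2019.
\bibitem[Fis19]{Fis19} C.~O.~Fischer. \emph{New Results on the Probabilistic Analysis of Online Bin Packing and its Variants}. PhD thesis, Universit\"at Bonn, 2019.
\bibitem[HKS24]{HKS24} A.~Hebbar, A.~Khan, and K.~V.~N.~Sreenivas. Bin packing under random-order: Breaking the barrier of 3/2. In \emph{SODA}, pages 4177--4219, 2024.
\bibitem[Ken96]{Ken96} C.~Kenyon. Best-fit bin-packing with random order. In \emph{SODA}, pages 359--364, 1996.
\bibitem[KK82]{KK82} N.~Karmarkar and R.~M.~Karp. An efficient approximation scheme for the one-dimensional bin-packing problem. In \emph{FOCS}, pages 312--320, 1982.
\bibitem[LL21]{LL21} S.~Liu and X.~Li. Online bin packing with known $T$. arXiv:2112.03200, 2021.
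\bibitem[LS89]{LS89} T.~Leighton and P.~Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica}, 9(2):161--187, 1989.
\bibitem[Lue82]{Lue82} G.~S.~Lueker. An average-case analysis of bin packing with uniformly distributed item sizes. Technical Report 181, University of California, Irvine, 1982.
\bibitem[Ros70]{Ros70} H.~P.~Rosenthal. On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables. \emph{Israel Journal of Mathematics}, 8:273--303, 1970.
\bibitem[RT93a]{RT93a} W.~T.~Rhee and M.~Talagrand. On line bin packing with items of random size. \emph{Mathematics of Operations Research}, 18(2):438--445, 1993.
\bibitem[RT93b]{RT93b} W.~T.~Rhee and M.~Talagrand. On-line bin packing of items of random sizes, II. \emph{SIAM Journal on Computing}, 22(6):1251--1256, 1993.
\bibitem[Sho86]{Sho86} P.~W.~Shor. The average-case analysis of some on-line algorithms for bin packing. \emph{Combinatorica}, 6(2):179--200, 1986.
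\bibitem[Sho91]{Sho91} P.~W.~Shor. How to pack better than Best Fit: Tight bounds for average-case on-line bin packing. In \emph{FOCS}, pages 752--759, 1991.
\end{thebibliography}
\end{document}
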